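\documentclass[11pt]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand\E{\mathop{\mathbb{E}}}
\newcommand\F{\mathbb{F}}
\newcommand\eps{\varepsilon}
\newcommand\Gr{\mathsf{Gr}}
\newcommand\rej{\mathsf{rej}}
\newcommand\D{\mathsf{D}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Var}{Var}

\title{Optimal Testing of Binary Reed-Muller Codes in the $1\%$ Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The flat test for the binary Reed-Muller code of degree $d$ sums a function $f$ over a random affine subspace of dimension $d+1$, and accepts if the sum is $0$. In the $99\%$ regime it has an optimal analysis: if it accepts with probability close to $1$, then $f$ is $O(2^{-d})$-close to degree $d$, and no constant depends on $d$. In the $1\%$ regime, where it accepts with probability only $1/2+\eps$, the available results are the inverse theorems for the Gowers norms, whose bounds deteriorate as $d$ grows.

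We prove an inverse theorem for the $1\%$ regime whose constants do not depend on $d$. If the test accepts with probability $1/2+\eps$, then there are $j\le C(\eps)$ independent directions and an affine subspace of codimension at most $C(\eps)$ on which the derivative of $f$ in these directions is $O(\log(1/\eps))\cdot 2^{-(d-j)}$-close to a polynomial of degree $d-j$. The distance bound is tight up to a constant factor, the derivatives cannot be avoided, and $C(\eps)$ is quasi-polynomial in $1/\eps$. If $f$ is global in a natural sense, then $f$ itself is $O(\log(1/\eps))\cdot 2^{-d}$-close to degree $d$. We also show that, for large $d$, the existence of many such decodings characterizes the functions that pass the test with probability bounded away from $1/2$.

The proof applies global hypercontractivity to the sets of subspaces along which the derivative of $f$ has a given large Fourier coefficient. This answers, over $\F_2$, a question of Kaufman and Minzer.
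\end{abstract}

\section{Introduction}
Low-degree tests are studied in two regimes. In the $99\%$ regime the test accepts almost always, and one wants to conclude that the given function is close to a low-degree polynomial. In the $1\%$ regime the test accepts only slightly more often than it would accept a random function, and one asks what algebraic structure accounts for this advantage.

For Reed-Muller codes over small fields, the $99\%$ regime is well understood. Following Alon et al.~\cite{AKKLR}, a sequence of works~\cite{BKSSZ,HSS,HRZS,KM,MZ} established \emph{optimal testing} results, in which the soundness of the test does not degrade with the degree. Kaufman and Minzer~\cite{KM} showed how to derive such results from expansion in the Grassmann graph. They ended their paper by asking whether this approach, or a similar one, applies in the $1\%$ regime.

We show that over $\F_2$ it does, and that it keeps the defining feature of optimal testing: the constants are independent of the degree. To our knowledge, this is the first structure theorem for the $1\%$ regime with this property.

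\subsection{Local testability of Reed-Muller codes in the $1\%$ regime}
Throughout, $V=\F_2^n$, and a \emph{$k$-flat} is an affine subspace of dimension $k$. We denote by $\delta_d(f)$ the relative Hamming distance of $f\colon V\to\F_2$ from the polynomials of degree at most $d$.

\begin{definition}
The \emph{$k$-flat test} picks a uniformly random $k$-flat $A$, and accepts if $\sum_{x\in A}f(x)=0$. We write its acceptance probability as $(1+\beta_k(f))/2$, and call $\beta_k(f)$ the \emph{bias} of the test.
\end{definition}

The $(d+1)$-flat test accepts exactly when $f|_A$ has degree at most $d$. Its bias equals the Gowers norm power $\|(-1)^f\|_{U^{d+1}}^{2^{d+1}}$, up to an additive error of $2^{d+2-n}$. Its optimal analysis is due to Bhattacharyya, Kopparty, Schoenebeck, Sudan and Zuckerman~\cite[Theorem 1]{BKSSZ}, and we use the following form of it.

\begin{thm}[\cite{BKSSZ}]\label{thm:99}
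There is an absolute constant $\kappa\in(0,1/2]$ such that for all $n>d$, if $\beta_{d+1}(f)\ge 1-\kappa$ then $\delta_d(f)\le 2^{-d}$.
\end{thm}

Suppose now that $\beta_{d+1}(f)\ge\eps$. Samorodnitsky~\cite{Sam} showed that if $d=2$, then $f$ correlates with a quadratic polynomial. For general $d$, Tao and Ziegler~\cite{TZ} showed that $f$ correlates with a \emph{non-classical} polynomial of degree $d$. The correlation is now known to be polynomial in $\eps$ for $d=2$~\cite{GGMT} and $d=3$~\cite{GP}, and there are quasi-polynomial bounds in all degrees over fields of high characteristic~\cite{Mil}. All of these results treat $d$ as a constant.

The direct analog of Theorem~\ref{thm:99} is false. Building on~\cite{LMS,GT}, it is shown in~\cite[Appendix]{BKSSZ} that for arbitrarily large $d$ there are functions with $\delta_d(f)=1/2-o(1)$ whose bias is at least an absolute positive constant. Thus a theorem that is uniform in $d$ needs a different conclusion. As in the Grassmann agreement test of the $2$-to-$2$ Games Theorem~\cite{DKKMS,BKS,KMS}, the conclusion that we prove holds after zooming in and out.

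For a linear subspace $Q$, let $f_Q(x)=\sum_{y\in Q}f(x+y)$. If $v_1,\ldots,v_j$ is a basis of $Q$, then $f_Q$ is the derivative $D_{v_1}\cdots D_{v_j}f$, where $D_vf(x)=f(x+v)+f(x)$.

\begin{definition}
A \emph{zoom} is a pair $Z=(Q,W)$, where $Q$ is a linear subspace and $W$ is a flat satisfying $W+Q=W$. Its \emph{order} is $\dim Q+\codim W$. We denote by $f_Z\colon W/Q\to\F_2$ the function induced by $f_Q$. A flat $A$ \emph{lies in} $Z$ if $A\subseteq W$ and $A+Q=A$.
\end{definition}

If $\dim Q=j$, then the $(d+1)$-flat test on $f$, conditioned on the flat lying in $Z$, is the $(d+1-j)$-flat test on $f_Z$. Our main result is the following.

\begin{thm}\label{thm:main}
For every $\eps\in(0,1/2]$ there is $C=2^{O(\log^2(1/\eps))}$ such that the following holds for all $n>d$. If $f\colon\F_2^n\to\F_2$ passes the $(d+1)$-flat test with probability at least $1/2+\eps$, then there is a zoom $Z=(Q,W)$ of order at most $C$, with $j=\dim Q\le d$, such that
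\[
\delta_{d-j}(f_Z)\le O(\log(1/\eps))\cdot 2^{-(d-j)}.
\]
Both implied constants are absolute.
\end{thm}

For large $d$, then, an advantage of $1\%$ already forces agreement with a classical polynomial on all but an exponentially small fraction of a zoom. In terms of correlation, this gives:

\begin{corollary}\label{cor:corr}
In the setting of Theorem~\ref{thm:main}, with $C$ enlarged if necessary, suppose that $d\ge 2C$. Then there are $j\le C$ linearly independent directions such that $\delta_{d-j}(D_{v_1}\cdots D_{v_j}f)\le 1/2-2^{-C-2}$.
\end{corollary}

\begin{remark}
We comment on the form of the theorem.
\begin{enumerate}
\item It has content when $d$ and $n-d$ are large compared to $C$. It therefore complements the inverse theorems for fixed $d$, and does not imply them.
\item The derivatives cannot be avoided. The examples of~\cite{BKSSZ} above violate Corollary~\ref{cor:corr} with $j=0$.
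\item The distance bound is tight. Fix a small $\eps$ and a large $d$, and let $n\to\infty$. Let the values of $f$ be independent, each equal to $1$ with probability $\rho=2^{-d-3}\ln(1/\eps)$. The bias tends to $(1-2\rho)^{2^{d+1}}\approx\sqrt{\eps}$. The values of $f_Z$ are independent and equal to $1$ with probability $\Theta(2^j\rho)$. A union bound over zooms and polynomials then gives $\delta_{d-j}(f_Z)=\Omega(2^j\rho)$ for all zooms of bounded order.
\end{enumerate}
\end{remark}

\subsection{Global functions and a characterization}
Call $f$ \emph{$(C,c)$-global} if conditioning on a zoom of order at most $C$ never raises the acceptance probability of the $(d+1)$-flat test by more than $c$. For global functions no zoom is needed, and Theorem~\ref{thm:99} extends to the whole $1\%$ regime.

\begin{thm}\label{thm:global}
For every $\eps\in(0,1/2]$ there are $C,c>0$ such that the following holds whenever $d,n-d\ge 2C$. If $f$ is $(C,c)$-global and passes the $(d+1)$-flat test with probability at least $1/2+\eps$, then $\delta_d(f)\le O(\log(1/\eps))\cdot 2^{-d}$, with an absolute implied constant.
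\end{thm}

A single zoom contains few flats, so it cannot account for the bias on its own. Our third result shows that there are enough good zooms to account for it.

\begin{definition}
A \emph{$C$-decoding} of $f$ consists of a zoom $Z=(Q,W)$ of order at most $C$ with $j=\dim Q\le d$, and a polynomial $P$ of degree at most $d-j$ that differs from $f_Z$ on at most a $C2^{-(d-j)}$ fraction of $W/Q$. It \emph{explains} a $(d+3)$-flat $A$ if $A$ lies in $Z$, and $P$ differs from $f_Z$ on at most $32C$ points of $A/Q$.
\end{definition}

By Markov's inequality, a $C$-decoding explains at least $3/4$ of the $(d+3)$-flats that lie in its zoom.

\begin{thm}\label{thm:char}
Let $n\ge d+3$ and $f\colon\F_2^n\to\F_2$.
\begin{enumerate}
\item For every $\eps\in(0,1/2]$ there are $C,\delta,d_0>0$, depending only on $\eps$, with the following property. If $d,n-d\ge d_0$ and $f$ passes the $(d+1)$-flat test with probability at least $1/2+\eps$, then at least a $\delta$ fraction of all $(d+3)$-flats are explained by $C$-decodings of $f$.
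\item Conversely, if a $\delta$ fraction of the $(d+3)$-flats are explained by $C$-decodings of $f$, then $f$ passes the $(d+1)$-flat test with probability at least $1/2+2^{-34C-2}\delta-2^{-d-1}$.
\end{enumerate}
\end{thm}

\subsection{Our techniques}
The argument of~\cite{KM} applies small-set expansion to the set of rejecting flats. In the $1\%$ regime this set has measure close to $1/2$, so we need other sets. Put $k=d+1$, and consider the derivatives $F_L=(-1)^{f_L}$ along subspaces $L$ of dimension $k-1$. The bias of the test is essentially the average of $(\E F_L)^2$. We distinguish two cases, according to how much $(\E F_L)^2$ varies between neighbouring subspaces.

\paragraph{Zooming.} Suppose that it varies noticeably. For a non-zero frequency $\eta$, let $S_\eta$ be the set of subspaces $L$ for which $\widehat{F_L}(\eta)$ is large. By Parseval, the total measure of all the sets $S_\eta$ is bounded. We show that one of them expands poorly, so by global hypercontractivity it is dense in a zoom. Inside this zoom the character $\eta$ is constant, and its Fourier mass is added to the bias. A positivity argument shows that the original bias is not lost, so the bias grows by a constant.

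\paragraph{Lowering the degree.} Suppose that it barely varies. Then the derivatives along subspaces of dimension $k-2$ have a single dominant Fourier coefficient. It follows that the sign of $\E F_L$ is nearly linear along lines of the Grassmannian, and hence is close to the top form of a polynomial $P$ of degree $k-1$. The function $f+P$ then passes the $(k-1)$-flat test with bias close to $\sqrt{\beta_k(f)}$. This step takes the place of the local correction in~\cite{KM}.

\medskip
Both steps increase the bias, so after boundedly many of them we can apply Theorem~\ref{thm:99}. Only $\log\log(1/\eps)+O(1)$ steps are of the second type. Each of these costs a factor of $2$ in the distance, which gives the tight bound.

\section{Preliminaries}
We denote by $\Gr(V,\ell)$ the set of $\ell$-dimensional linear subspaces of $V$, with the uniform measure $\mu$. For a subspace $L$, write
\[
F_L=(-1)^{f_L},\qquad b(L)=\E_x F_L(x),\qquad m_L(\xi)=\widehat{F_L}(\xi)^2\quad(\xi\in V^*),
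\]
where the characters are $\chi_\xi(x)=(-1)^{\xi(x)}$. Then $\beta_k(f)=\E_{L\in\Gr(V,k)}b(L)$. The weights $m_L(\xi)$ sum to $1$ and are supported on $L^\perp$, and $m_L(0)=b(L)^2$.

A zoom $(Q,W)$ is \emph{linear} if $W$ is a linear subspace. The subspaces that lie in it are those with $Q\subseteq L\subseteq W$. For a general zoom, we view $W/Q$ as a vector space by choosing an origin. A zoom of $W/Q$ is then also a zoom of $V$, and the orders add up. If $P$ has degree at most $e$, then $P_Z$ has degree at most $e-\dim Q$.

\subsection{Relating different testers}
\begin{lemma}\label{lem:square}
For $1\le k\le n$ we have $\beta_k(f)\le\E_{L\in\Gr(V,k-1)}b(L)^2\le\beta_k(f)+2^{k-n}$. In particular, $\beta_k(f)\ge\beta_{k-1}(f)^2-2^{k-n}$.
\end{lemma}
\begin{proof}
We have $b(L)^2=\E_v\E_xF_L(x)F_L(x+v)$. The inner expectation is $1$ if $v\in L$, and is $b(L+\langle v\rangle)$ otherwise. Hence $\E b(L)^2=p+(1-p)\beta_k(f)$ for $p=2^{k-1-n}$. The last assertion follows by Cauchy-Schwarz.
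\end{proof}

We also use the dual description of the test, as in~\cite{BGHMRS}. Let $r=n-k$, let $\ell_1,\ldots,\ell_r$ be independent uniform affine functions on $V$, and set
\[
\tilde\beta_r(f)=\E_{\ell_1,\ldots,\ell_r}(-1)^{\sum_x f(x)\ell_1(x)\cdots\ell_r(x)}.
\]
Except with probability at most $2^{-k}$, the linear parts of the $\ell_i$ are independent. In that case $\{\ell_1=\cdots=\ell_r=1\}$ is a uniform $k$-flat. Therefore
\begin{equation}\label{eq:dual}
|\tilde\beta_r(f)-\beta_k(f)|\le 2^{1-k}.
\end{equation}

The next lemma says that a linear zoom cannot noticeably decrease the bias. Its proof uses the positivity argument behind the monotonicity of analytic rank~\cite{Lov}.

\begin{lemma}\label{lem:monotone}
Let $Z=(Q,W)$ be a linear zoom of order at most $J<\min(k,n-k)$. For a uniform $L\in\Gr(V,k-1)$ lying in $Z$,
\[
\E b(L)^2\ge\beta_k(f)-2^{J+2-k}-2^{J+k-n}.
\]
\end{lemma}
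\begin{proof}
Let $j=\dim Q$, let $k'=k-j$, and let $g$ be the function induced by $f_Q$ on $V/Q$. The exponent in $\tilde\beta_r(f)$ is linear in each $\ell_i$. If we fix the other functions and average over $\ell_i$ in a subspace, we get $1$ when the exponent vanishes on that subspace, and $0$ otherwise. So restricting the $\ell_i$, one at a time, to the $Q$-invariant affine functions cannot decrease the expectation. The restricted expectation is $\tilde\beta_r(g)$. Applying~\eqref{eq:dual} to both $f$ and $g$ gives $\beta_{k'}(g)\ge\beta_k(f)-2^{J+2-k}$.

Next, for $h\in(V/Q)^{k'-1}$ let
\[
\Lambda(h)=\Big(\E_x(-1)^{D_{h_1}\cdots D_{h_{k'-1}}g(x)}\Big)^2.
\]
If the $h_i$ are independent and span $L/Q$, then $\Lambda(h)=b(L)^2$. Otherwise $\Lambda(h)=1$. By Lemma~\ref{lem:square}, the average of $\Lambda$ is at least $\beta_{k'}(g)$. As a function of a single $h_i$, $\Lambda$ is the square of an autocorrelation, so its Fourier coefficients are non-negative. Thus restricting the $h_i$, one at a time, to $W/Q$ cannot decrease the average. Finally, $k'-1$ uniform vectors in $W/Q$ are dependent with probability at most $2^{J+k-n}$.
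\end{proof}

\subsection{Expansion and pseudo-randomness}
The Grassmann walk on $\Gr(V,\ell)$ moves from $L$ to a uniform $K\subset L$ of dimension $\ell-1$, and then to a uniform $L'\supset K$ of dimension $\ell$. By the formula for the spectrum of Grassmann graphs~\cite[Section 9.3]{BCN}, its second eigenvalue is
\[
\frac{2(2^{\ell-1}-1)(2^{n-\ell}-1)}{(2^\ell-1)(2^{n-\ell+1}-1)}<\frac12 .
\]
Composing the averaging operators between consecutive dimensions, we get:

\begin{fact}\label{fact:sample}
Let $g\colon\Gr(V,a)\to\mathbb{R}$. For $M\in\Gr(V,a')$, let $g'(M)$ be the average of $g$ over the subspaces that contain $M$ or are contained in it. Then $\Var g'\le 2^{-|a-a'|}\Var g$.
\end{fact}

For a non-empty $S\subseteq\Gr(V,\ell)$, let $1-\Phi(S)$ be the probability that one step of the walk from a uniform element of $S$ stays in $S$. Khot, Minzer and Safra~\cite{KMS} proved that poorly expanding sets are dense in a zoom. We need a version that holds for all dimensions, and we derive it from the small-set expansion theorem for the shortcode graph of Ellis, Kindler and Lifshitz.

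\begin{thm}[\cite{EKL}]\label{thm:EKL}
There is an absolute constant $C_0\in\mathbb{N}$ such that the following holds for all $r\ge1$. Let $S$ be a non-empty set of linear maps $U\to V$ over $\F_2$. Suppose that $\Pr[A+B\in S]\ge 2^{-r}$ for a uniform $A\in S$ and a uniform map $B$ of rank $1$. Then there are a linear map $A_0$ and subspaces $U_1\subseteq U$, $V_1\subseteq V$ with $\dim U_1+\codim V_1\le C_0r$, such that $S$ has density at least $2^{-C_0r^2}$ among the maps $A$ for which $A-A_0$ vanishes on $U_1$ and has image in $V_1$.
\end{thm}

\begin{corollary}\label{cor:expansion}
For $\lambda\in(0,1/2]$ there are $J=O(\log(1/\lambda))$ and $\gamma=2^{-O(\log^2(1/\lambda))}$ such that the following holds. If $J\le\ell\le n-J$ and $S\subseteq\Gr(V,\ell)$ satisfies $1-\Phi(S)\ge\lambda$, then $S$ has density at least $\gamma$ in some linear zoom of order at most $J$.
\end{corollary}
\begin{proof}
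Let $r=\lceil\log_2(4/\lambda)\rceil$, $J=2C_0r$ and $\gamma=2^{-C_0r^2}$. Let $U=\F_2^\ell$, and let $\tilde S$ be the set of injective linear maps $U\to V$ whose image is in $S$. Pick uniformly $A\in\tilde S$, a non-zero $a\in U^*$, and $y\in V$. With probability at least $1/2$, the map $e\mapsto Ae+a(e)y$ is injective. Given this, its image is a step of the Grassmann walk from the image of $A$, through $K=A(\ker a)$. After discarding the case $y=0$, we see that $\tilde S$ satisfies the hypothesis of Theorem~\ref{thm:EKL}, since $\lambda/2-2^{-n}\ge 2^{-r}$.

Take $A_0,U_1,V_1$ from that theorem, and put $j=\dim U_1+\codim V_1$. Choose a basis $e_1,\ldots,e_\ell$ of $U$ that starts with a basis of $U_1$ and satisfies $A_0e_i\in V_1$ for all $i>j$. For a uniform map $A$ in the restriction, the vectors $Ae_i$ are independent random variables, and those with $i>j$ are uniform in $V_1$. Fix $Ae_1,\ldots,Ae_j$ so that $A\in\tilde S$ still has probability at least $\gamma$, and let $Q$ be their span. Conditioned on $A$ being injective, its image is a uniform $\ell$-dimensional subspace in the zoom $(Q,Q+V_1)$. This zoom has order at most $2j\le J$.
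\end{proof}

\subsection{Alternating forms}
A \emph{pencil} in $\Gr(V,m)$ is the set of three subspaces lying between given subspaces $K\subset N$ of dimensions $m-1$ and $m+1$. For $\sigma\colon\Gr(V,m)\to\F_2$, let $\rej(\sigma)$ be the fraction of pencils on which $\sigma$ has a non-zero sum. The functions with $\rej(\sigma)=0$ form the \emph{Grassmann code} $\mathcal{C}(V,m)$.

Define $\omega(h_1,\ldots,h_m)=\sigma(\langle h_1,\ldots,h_m\rangle)$ for independent vectors, and $\omega(h_1,\ldots,h_m)=0$ for dependent ones. The pencil conditions say exactly that $\omega$ is linear in each argument. So the codewords are the alternating $m$-linear forms. Given such a form and a basis $e_1,\ldots,e_n$, the polynomial
\begin{equation}\label{eq:top}
P(x)=\sum_{|T|=m}\omega(\langle e_i: i\in T\rangle)\prod_{i\in T}x_i
\quad\text{satisfies}\quad P_L\equiv\omega(L)\ \text{ for all }L\in\Gr(V,m).
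\end{equation}
Indeed, the $m$-fold derivative of $P$ is an alternating form that agrees with $\omega$ on basis vectors. The following auxiliary lemma is proved in the appendix.

\begin{lemma}\label{lem:pencil}
There is an absolute constant $C_1$ such that if $m,n-m\ge C_1$, then every $\sigma\colon\Gr(V,m)\to\F_2$ is within relative distance $C_1\rej(\sigma)$ of $\mathcal{C}(V,m)$.
\end{lemma}

\section{Decoding in a zoom: proof of Theorem~\ref{thm:main}}\label{sec:main}
For $K\in\Gr(V,k-2)$, consider the autocorrelation
\[
\phi_K(v)=\E_xF_K(x)F_K(x+v)=\sum_\xi m_K(\xi)\chi_\xi(v).
\]
It equals $b(K+\langle v\rangle)$ whenever $v\notin K$. The Fourier coefficient of $\phi_K^2$ at $\eta$ is
\[
\rho_K(\eta)=\sum_\xi m_K(\xi)m_K(\xi+\eta).
\]
The two cases of the proof are separated by the quantity $\mathcal{E}_k(f)=\E_K\mathcal{E}_K$, where
\[
\mathcal{E}_K=\Var_{v\in V}\big[\phi_K(v)^2\big]=\sum_{\eta\ne0}\rho_K(\eta)^2 .
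\]

\subsection{Step 1: increasing the bias by a zoom}
The set $\mathcal{Y}$ in the next proposition is needed only in Section~\ref{sec:char}. Until then we take $\mathcal{Y}=\emptyset$.

\begin{proposition}\label{prop:zoom}
For $\lambda\in(0,1/2]$ there are $J=O(\log(1/\lambda))$, $c=2^{-O(\log^2(1/\lambda))}$ and $n_0=O(\log^2(1/\lambda))$ such that the following holds. Suppose that $k,n-k\ge n_0$ and $\mathcal{E}_k(f)\ge\lambda$. Let $\mathcal{Y}\subseteq\Gr(V,k-1)$ have measure at most $c$. Then there are a linear zoom $(Q,W)$ of order at most $J$ and a coset $W'$ of $W$ such that:
\begin{enumerate}
\item $\beta_{k-\dim Q}(f_{(Q,W')})\ge\beta_k(f)+c$;
\item at least a $c$ fraction of the $(k-1)$-dimensional subspaces in $(Q,W)$ are not in $\mathcal{Y}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Corollary~\ref{cor:expansion} with parameter $\lambda^2/16$, and denote the resulting constants by $J-1$ and $\gamma$. Set $c=\gamma\lambda/16$.

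The Fourier coefficient at $\eta$ of the function $x\mapsto F_K(x)F_K(x+v)$ is $\sum_\xi\widehat{F_K}(\xi)\widehat{F_K}(\xi+\eta)\chi_\xi(v)$. By Parseval, its mean square over $v$ is $\rho_K(\eta)$. This function is the constant $1$ for $v\in K$, and is $F_{K+\langle v\rangle}$ otherwise. Hence, for $\eta\ne0$ we have $\rho_K(\eta)\le\E_{L\supset K}m_L(\eta)$, where $\dim L=k-1$. So for a random step $(L,L')$ of the walk on $\Gr(V,k-1)$,
\begin{equation}\label{eq:collide}
\E_{L,L'}\sum_{\eta\ne0}m_L(\eta)m_{L'}(\eta)\ge\mathcal{E}_k(f)\ge\lambda .
\end{equation}

For $\eta\ne0$, define
\[
S_\eta=\{L\in\Gr(V,k-1)\setminus\mathcal{Y}: m_L(\eta)\ge\lambda/8\}.
\]
The sum in~\eqref{eq:collide} is always at most $1$, so the pairs that meet $\mathcal{Y}$ contribute at most $2c\le\lambda/4$. The terms in which one of the two factors is below $\lambda/8$ contribute at most $\lambda/4$. It follows that
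\[
\sum_{\eta\ne0}\Pr[L,L'\in S_\eta]\ge\frac\lambda2,
\qquad\text{whereas}\qquad
\sum_{\eta\ne0}\mu(S_\eta)\le\frac8\lambda .
\]
Thus some non-empty $S_\eta$ satisfies $1-\Phi(S_\eta)\ge\lambda^2/16$. By Corollary~\ref{cor:expansion}, it has density at least $\gamma$ in a linear zoom $(Q,W)$ of order at most $J-1$. All members of $S_\eta$ are contained in $\ker\eta$, so we may replace $W$ by $W\cap\ker\eta$ without decreasing this density. Now the order is at most $J$ and $\eta\in W^\perp$. The second item holds because $S_\eta$ is disjoint from $\mathcal{Y}$.

For every $L$ in the zoom, Parseval on $V/W$ gives
\[
\E_{W'}\Big(\E_{x\in W'}F_L(x)\Big)^2=\sum_{\xi\in W^\perp}m_L(\xi)\ge b(L)^2+m_L(\eta),
\]
where $W'$ is a uniform coset of $W$. We average over $L$ in the zoom. By Lemma~\ref{lem:square}, the left-hand side becomes at most $\E_{W'}\beta_{k-\dim Q}(f_{(Q,W')})+2^{J+k-n}$. The average of $m_L(\eta)$ is at least $\gamma\lambda/8=2c$, and the average of $b(L)^2$ is bounded in Lemma~\ref{lem:monotone}. Hence some coset $W'$ satisfies
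\[
\beta_{k-\dim Q}(f_{(Q,W')})\ge\beta_k(f)+2c-2^{J+2-k}-2^{J+1+k-n}.
\]
Taking $n_0=J+\lceil\log_2(1/c)\rceil+3$ gives the first item.
\end{proof}

\subsection{Step 2: increasing the bias by lowering the degree}
\begin{proposition}\label{prop:lower}
There is an absolute constant $C_2$ such that the following holds. Suppose that $k,n-k\ge C_2$, that $\beta=\beta_k(f)>0$, and that $\mathcal{E}_k(f)\le\lambda$. Then there is a polynomial $P$ of degree at most $k-1$ such that
\[
\beta_{k-1}(f+P)\ge\sqrt\beta-C_2\sqrt\lambda/\beta .
\]
\end{proposition}
\begin{proof}
Take $C_2=120C_1+2$. We may assume that $\sqrt\lambda\le\beta$, as otherwise the right-hand side is below $-1$. Below, $K$ and $L$ have dimensions $k-2$ and $k-1$.

We first show that $u(L)=b(L)^2$ is nearly constant. Its mean $\bar u$ is at least $\beta$ by Lemma~\ref{lem:square}. Conditioning on $v\notin K$, an event of probability at least $1/2$, shows that the variance of $u$ over $L\supset K$ is at most $2\mathcal{E}_K$. By the law of total variance and Fact~\ref{fact:sample}, we get $\Var u\le2\lambda+\frac12\Var u$. So $\Var u\le4\lambda$, and hence
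\begin{equation}\label{eq:const}
\Pr[u<\beta/2]\le\frac{16\lambda}{\beta^2},
\qquad
\E|b(L)|\ge\sqrt{\bar u}-\frac{\E|u-\bar u|}{\sqrt{\bar u}}\ge\sqrt\beta-\frac{2\sqrt\lambda}{\beta}.
\end{equation}

Next we show that $\phi_K$ is close to a multiple of a character. Let $\xi_K\in K^\perp$ maximize $m_K$, and put
\[
R_K=\sum_{\xi\ne\xi_K}m_K(\xi)^2=\E_v\big(\phi_K(v)-m_K(\xi_K)\chi_{\xi_K}(v)\big)^2 .
\]
All terms of $\rho_K(\eta)$ are non-negative, so
\[
\mathcal{E}_K\ge\sum_{\eta\ne0}\sum_\xi m_K(\xi)^2m_K(\xi+\eta)^2
=\sum_\xi m_K(\xi)^2\sum_{\xi'\ne\xi}m_K(\xi')^2\ge R_K^2 .
\]
Thus $\E_KR_K\le\sqrt\lambda$.

Define $\sigma(L)=0$ if $b(L)\ge0$, and $\sigma(L)=1$ otherwise. Pick a uniform $K$ and a uniform $v\notin K$, and let $L=K+\langle v\rangle$. If $\sigma(L)\ne\xi_K(v)$, then
\[
\big(\phi_K(v)-m_K(\xi_K)\chi_{\xi_K}(v)\big)^2\ge u(L).
\]
By~\eqref{eq:const} and Markov's inequality,
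\[
\Pr[\sigma(L)\ne\xi_K(v)]\le\frac{16\lambda}{\beta^2}+\frac2\beta\cdot2\sqrt\lambda\le\frac{20\sqrt\lambda}\beta .
\]
A pencil consists of $K+\langle v\rangle$, $K+\langle w\rangle$ and $K+\langle v+w\rangle$, and $\xi_K(v)+\xi_K(w)+\xi_K(v+w)=0$. A union bound therefore gives $\rej(\sigma)\le60\sqrt\lambda/\beta$.

By Lemma~\ref{lem:pencil}, there is an alternating form $\omega$ within distance $60C_1\sqrt\lambda/\beta$ of $\sigma$. Let $P$ be the polynomial in~\eqref{eq:top}. Then
\[
\beta_{k-1}(f+P)=\E_L b(L)(-1)^{\omega(L)}\ge\E|b(L)|-2\Pr[\sigma(L)\ne\omega(L)],
\]
and the proposition follows from~\eqref{eq:const}.
\end{proof}

\subsection{Iterating}\label{sec:iterate}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda=(\kappa\eps^2/(8C_2))^2$, and take $J,c,n_0$ from Proposition~\ref{prop:zoom}. Put
\[
s_0=\big\lceil\log_2\big((4/\kappa)\ln(1/\eps)\big)\big\rceil,
\qquad
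C=\lceil J/c\rceil+2^{s_0}+n_0+C_2+1=2^{O(\log^2(1/\eps))}.
\]
If $d<C$, take $W=V$ and any $Q$ of dimension $d$; the required bound is then trivial. If $n-d<C$, take $Q=0$ and any $d$-flat $W$. So we assume that $d,n-d\ge C$.

We maintain a zoom $Z=(Q,W)$ with $j=\dim Q$, a counter $s$, and a function $g=f_Z+P$ with $\deg P\le d-j$. The current dimension of the test is $k=d+1-j-s$, and the current bias is $\beta=\beta_k(g)$. Initially $Z=(0,V)$, $s=0$ and $g=f$, so $\beta\ge\eps$. As long as $\beta<1-\kappa$, we perform one of two steps.
\begin{itemize}
\item If $\mathcal{E}_k(g)\ge\lambda$, we pass to the zoom of $g$ given by Proposition~\ref{prop:zoom}. This increases $\beta$ by at least $c$, and increases the order of $Z$ by at most $J$.
\item Otherwise, we add to $g$ the polynomial given by Proposition~\ref{prop:lower}, and increase $s$ by $1$.
\end{itemize}
Both steps preserve the condition $\deg P\le d-j$.

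Consider a step of the second type, and write $\alpha=\ln(1/\beta)$, so that $\alpha>\kappa$. As long as $\beta\ge\eps$, we have $C_2\sqrt\lambda/\beta\le(\kappa/8)\sqrt\beta$. The new value of $\alpha$ is therefore at most $\alpha/2+\kappa/4$. In other words, the positive quantity $\alpha-\kappa/2$ is at least halved.

In particular $\beta$ never decreases, so there are at most $1/c$ steps of the first type. The $s$-th step of the second type can occur only if $\kappa/2<2^{-(s-1)}\ln(1/\eps)$, so $s\le s_0$. By the choice of $C$, the dimension requirements of both propositions hold throughout.

When the process stops, $Z$ has order at most $C$ and $\beta_k(g)\ge1-\kappa$. Theorem~\ref{thm:99} gives
\[
\delta_{d-j}(f_Z)\le\delta_{k-1}(g)\le2^{-(k-1)}\le2^{s_0}\cdot2^{-(d-j)},
\]
and $2^{s_0}=O(\log(1/\eps))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:corr}]
If $C$ is large enough and $d\ge 2C$, then $d-j\ge1$ and $\delta_{d-j}(f_Z)\le1/4$. Extend a nearest polynomial to a polynomial $P$ on $V$ of degree at most $d-j$. Then $\E_x1_W(x)(-1)^{f_Q(x)+P(x)}\ge2^{-C-1}$. The function $1_W$ is the average of $(-1)^{\ell}$ over the affine functions $\ell$ that vanish on $W$. So for one such $\ell$, the polynomial $P+\ell$ has correlation at least $2^{-C-1}$ with $f_Q$.
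\end{proof}

\section{Global functions: proof of Theorem~\ref{thm:global}}
We run the same process, choosing the parameters so that a zoom step would contradict globalness. Let $k=d+1$ and $\beta=\beta_k(f)\ge\eps$, and let $s=s_0$ be as above. Then $\beta^{2^{-s}}\ge1-\kappa/2$.

Set $\theta_s=\kappa/2$. For $i=s-1,\ldots,0$, let $\lambda_i=(\eps\theta_{i+1}/(4C_2))^2$, let $c_i$ be the increment that Proposition~\ref{prop:zoom} gives for $\lambda_i$, and set
\[
\theta_i=\min(c_i/2,\ \theta_{i+1}^2/4,\ \eps/2).
\]
Choose $c=\frac14\min_{i<s}(c_i/2)^{2^i}$, and choose $C$ sufficiently large in terms of all these constants.

We claim that for each $i\le s$ there is a polynomial $P_i$ of degree at most $d$ with
\[
\beta_{k-i}(f+P_i)\ge\beta^{2^{-i}}-\theta_i .
\]
For $i=0$, take $P_0=0$. Assume the claim for some $i<s$, and let $g=f+P_i$.

Suppose that $\mathcal{E}_{k-i}(g)\ge\lambda_i$. Then Proposition~\ref{prop:zoom} gives a zoom $Z=(Q,W)$ of order at most $C$ such that $\beta_{k-i-j}(g_Z)\ge\beta^{2^{-i}}+c_i/2$, where $j=\dim Q$. We apply Lemma~\ref{lem:square} $i$ times. Since $\deg (P_i)_Z<k-j$, we get
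\[
\beta_{k-j}(f_Z)=\beta_{k-j}(g_Z)\ge\big(\beta^{2^{-i}}+c_i/2\big)^{2^i}-c\ge\beta+3c .
\]
Here the error terms of Lemma~\ref{lem:square} amount to at most $c$, because $n-d$ is large. Thus conditioning on $Z$ raises the acceptance probability by more than $c$, a contradiction.

So $\mathcal{E}_{k-i}(g)<\lambda_i$. As $\beta_{k-i}(g)\ge\eps/2$, Proposition~\ref{prop:lower} gives $P_{i+1}$ with
\[
\beta_{k-i-1}(f+P_{i+1})\ge\sqrt{\beta^{2^{-i}}-\theta_i}-\theta_{i+1}/2\ge\beta^{2^{-i-1}}-\theta_{i+1}.
\]
This proves the claim. For $i=s$ it gives $\beta_{k-s}(f+P_s)\ge1-\kappa$, so $\delta_d(f)\le2^{s}\cdot 2^{-d}$ by Theorem~\ref{thm:99}.\qed

\section{The characterization: proof of Theorem~\ref{thm:char}}\label{sec:char}
\subsection{Finding many decodings}
We show that the process of Section~\ref{sec:iterate} can be steered away from any small set of flats.

\begin{lemma}\label{lem:avoid}
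For all $J,\Delta\in\mathbb{N}$ and $c,\tau\in(0,1)$ there are $\delta=\delta(J,\Delta,c,\tau)>0$ and $n_1$ such that the following holds. Suppose that $\ell\le m\le\ell+\Delta$ and $\ell,n-m\ge n_1$. Let $w\colon\Gr(V,m)\to[0,1]$ have mean at most $\delta$. Then there is $\mathcal{Y}\subseteq\Gr(V,\ell)$ of measure at most $c$ with the following property: in every linear zoom of order at most $J$ in which the mean of $w$ exceeds $\tau$, the density of $\mathcal{Y}$ exceeds $1-c$.
\end{lemma}
\begin{proof}
Choose $t$ with $2^{2-t}/\tau^2<c$, and set $\theta=2^{-(2t+\Delta+2)J}\tau/2$, $\delta=c\theta$ and $n_1=t+J$. Given $L\in\Gr(V,\ell)$, pick a uniform $K\subset L$ of dimension $\ell-t$, and then a uniform $M\supset K$ of dimension $m$. Let $w'(L)=\E w(M)$, and let $\mathcal{Y}=\{L: w'(L)\ge\theta\}$. By Markov's inequality, $\mu(\mathcal{Y})\le c$.

Let $(Q,W)$ be a zoom as in the statement, and let $L$ lie in it. Then
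\[
\Pr[Q\subseteq K]=\prod_{i=0}^{\dim Q-1}\frac{2^{\ell-t}-2^i}{2^\ell-2^i}\ge2^{-(t+1)J}.
\]
The same calculation for annihilators shows that, for each $K$, the event $M\subseteq W$ has probability at least $2^{-(t+\Delta+1)J}$. This probability does not depend on $K$.

Let $w''(L)$ be the expectation of $w(M)$ conditioned on both events. The conditioned process is the same down-up process performed in $W/Q$. So, over $L$ in the zoom, $w''$ has mean greater than $\tau$, and by Fact~\ref{fact:sample} it has variance at most $2^{-t}$. By Chebyshev's inequality, $w''(L)\ge\tau/2$ for more than a $1-c$ fraction of these $L$. Each such $L$ has $w'(L)\ge\theta$.
\end{proof}

\begin{proof}[Proof of the first item]
Take $J,c,s_0,C$ as in Section~\ref{sec:iterate}, and let $N=\lfloor1/c\rfloor$. Define $\tau_N=1/2$ and
\[
\tau_{i}=\min\big(\tau_{i+1},\ \delta(J,s_0+3,c,2^{-J}\tau_{i+1})\big)\qquad(i=N-1,\ldots,0).
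\]
Set $\delta=\tau_0$, and take $d_0$ large enough for all the applications of Lemma~\ref{lem:avoid} below. Let $\mathcal{X}$ be the set of $(d+3)$-flats that are explained by some $C$-decoding. Suppose towards contradiction that its measure is less than $\delta$.

We run the process of Section~\ref{sec:iterate}, maintaining that after $i$ zoom steps the density of $\mathcal{X}$ in the current zoom is at most $\tau_i$. Steps of the second type do not change the zoom.

Consider the next zoom step. The $(d+3)$-flats in the current zoom $(Q,W)$ correspond to the $m$-flats of $W/Q$, where $m=d+3-j$. For $M\in\Gr(W/Q,m)$, let $w(M)$ be the fraction of the translates of $M$ that belong to $\mathcal{X}$. The mean of $w$ is at most $\tau_i$. Apply Lemma~\ref{lem:avoid} with $\ell=k-1=m-s-3$ and $\tau=2^{-J}\tau_{i+1}$, and use the resulting set $\mathcal{Y}$ in Proposition~\ref{prop:zoom}.

By the second item of that proposition, $w$ has mean at most $2^{-J}\tau_{i+1}$ in the linear zoom that it produces. This mean is the average of the densities of $\mathcal{X}$ in the at most $2^J$ zooms given by the cosets. So each of these densities is at most $\tau_{i+1}$, as required.

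The process ends with a $C$-decoding, since $2^{s_0}\le C$, and $\mathcal{X}$ has density at most $1/2$ in its zoom. But this decoding explains at least $3/4$ of the flats in its zoom, a contradiction.
\end{proof}

\subsection{The converse}
\begin{proof}[Proof of the second item]
Let $r=n-d-1$. In the definition of $\tilde\beta_r(f)$, fix $\ell_3,\ldots,\ell_r$ and let $A=\{\ell_3=\cdots=\ell_r=1\}$. The remaining exponent is the bilinear form
\[
B_A(\ell_1,\ell_2)=\sum_{x\in A}f(x)\ell_1(x)\ell_2(x).
\]
Hence $\tilde\beta_r(f)=\E\,2^{-\mathrm{rank}(B_A)}$. With probability at least $1/2$, the linear parts of $\ell_3,\ldots,\ell_r$ are independent, and then $A$ is a uniform $(d+3)$-flat.

Suppose that $A$ is explained by a $C$-decoding with zoom $Z=(Q,W)$ and polynomial $P$, and let $j=\dim Q$. The $Q$-invariant affine functions form a subspace of codimension $j$. On this subspace,
\[
B_A(\ell_1,\ell_2)=\sum_{y\in A/Q}f_Z(y)\ell_1(y)\ell_2(y)=\sum_{y\in A/Q}(f_Z+P)(y)\,\ell_1(y)\ell_2(y),
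\]
because $\deg(P\ell_1\ell_2)\le d-j+2<\dim(A/Q)$. The last expression is a sum of at most $32C$ forms of rank $1$. Thus $\mathrm{rank}(B_A)\le32C+2j\le34C$. We conclude that $\tilde\beta_r(f)\ge2^{-34C-1}\delta$, and~\eqref{eq:dual} finishes the proof.
\end{proof}

\section{Discussion and open questions}
Our results describe the $1\%$ regime over $\F_2$, uniformly in the degree, in terms of zooms. They leave several questions open.
\begin{enumerate}
\item \emph{Removing the derivatives.} Suppose that $\beta_{d+1}(f)\ge\eps$. Does $f$ itself correlate with a non-classical polynomial of degree $d$, with a bound that depends only on $\eps$? For large $d$, is $f$ close to a classical polynomial of degree $d+O_\eps(1)$? We do not know how to combine the decodings of Theorem~\ref{thm:char} into a single polynomial.
\item \emph{Other fields.} The question in~\cite{KM} was posed for every field size, and we treat only $\F_2$. Our proof uses that summing over a line is a first derivative. Over larger fields it is a derivative of higher order, and linear Fourier analysis no longer suffices.
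\item \emph{The order of the zoom.} Can one take $C=O(\log(1/\eps))$ in Theorem~\ref{thm:main}? This would give a meaningful statement for $\eps$ as small as $2^{-\Omega(\min(d,n-d))}$.
\end{enumerate}

\appendix
\section{Proof of Lemma~\ref{lem:pencil}}
The proof combines the induction over hyperplanes of~\cite{BKSSZ} with the transitivity argument of Raz and Safra~\cite{RS}. In this appendix all hyperplanes are linear. We write $\D(\sigma)$ for the minimum of $1/20$ and the relative distance of $\sigma$ from the Grassmann code. We write $\sigma|_H$ for the restriction of $\sigma$ to $\Gr(H,m)$.

\begin{claim}\label{claim:forms}
Let $\omega\in\mathcal{C}(V,m)$ be non-zero.
\begin{enumerate}
\item The form $\omega$ is non-zero on more than $1/4$ of $\Gr(V,m)$.
\item The functionals $\xi$ with $\omega|_{\ker\xi}=0$ span a space of dimension at most $m$.
\end{enumerate}
\end{claim}
\begin{proof}
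The subspace of vectors $v$ with $\omega(v,\cdot,\ldots,\cdot)=0$ meets trivially any $L$ with $\omega(L)=1$, so it has codimension at least $m$. By induction, $\omega$ is non-zero on $m$ uniform vectors with probability at least $\prod_{i=1}^m(1-2^{-i})>1/4$. Conditioning on the vectors being independent only increases this probability.

For the second item, suppose that there are $m+1$ independent such functionals, and extend them to a coordinate system. Every $m$-dimensional coordinate subspace lies in one of their kernels, so $\omega=0$.
\end{proof}

\begin{claim}\label{claim:glue}
If $m\ge1$ and $t=n-m\ge18$, then $\D(\sigma)\le\E_H\D(\sigma|_H)+3\cdot2^{-t/3}$, where $H$ is a uniform hyperplane.
\end{claim}
\begin{proof}
Let $\gamma=2^{-t/3}$. Let $\tau$ be the least number for which $\mathcal{H}=\{H:\D(\sigma|_H)\le\tau\}$ contains at least a $\gamma$ fraction of the hyperplanes. Then $\E_H\D(\sigma|_H)\ge\tau-\gamma$, so it suffices to show that $\D(\sigma)\le\tau+2\gamma$. We may assume that $\tau<1/20$. Note that $|\mathcal{H}|\ge\gamma2^{n-1}\ge2000\cdot2^m$.

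For each $H\in\mathcal{H}$, fix a form $\omega_H$ on $H$ within distance $\tau$ of $\sigma|_H$. Call $H,H'\in\mathcal{H}$ \emph{consistent} if $\omega_H$ and $\omega_{H'}$ agree on $H\cap H'$.

Fix $H\in\mathcal{H}$. For a uniform $H'\ne H$, the intersection $H\cap H'$ is a uniform hyperplane of $H$. By Fact~\ref{fact:sample} and Chebyshev's inequality, the probability that $\omega_H$ and $\sigma$ differ on more than $1/8$ of $\Gr(H\cap H',m)$ is at most
\[
\frac{2^{2-t}/20}{(1/8-1/20)^2}\le36\cdot2^{-t}.
\]
So this happens for at most $36\cdot2^m$ choices of $H'$. If it happens for neither $(H,H')$ nor $(H',H)$, then $H$ and $H'$ are consistent, by the first item of Claim~\ref{claim:forms}. Hence the members of $\mathcal{H}$ have at most $72\cdot2^m$ inconsistent partners on average. Let $\mathcal{H}'$ consist of those with at most $144\cdot2^m$ inconsistent partners. Then $|\mathcal{H}'|\ge|\mathcal{H}|/2$.

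Any two distinct $H,H'\in\mathcal{H}'$ are consistent. Indeed, more than $2^{m+2}$ hyperplanes $H''\in\mathcal{H}$ are consistent with both, and $\omega_H-\omega_{H'}$ vanishes on $H\cap H'\cap H''$ for each of them. The restrictions of their defining functionals to $H\cap H'$ take more than $2^m$ values. By the second item of Claim~\ref{claim:forms}, $\omega_H=\omega_{H'}$ on $H\cap H'$.

As $|\mathcal{H}'|>2^{m+1}$, there are $H_1,\ldots,H_{m+2}\in\mathcal{H}'$ with independent defining functionals. Extend these functionals to a coordinate system. Each $m$-dimensional coordinate subspace lies in some $H_i$. By consistency, the values of the forms $\omega_{H_i}$ on these subspaces define a form $\omega$ on $V$ that extends every $\omega_{H_i}$.

For any $H\in\mathcal{H}'$, the form $\omega|_H-\omega_H$ vanishes on every $H\cap H_i$. The restrictions to $H$ of the $m+2$ functionals span a space of dimension at least $m+1$. So $\omega|_H=\omega_H$, again by Claim~\ref{claim:forms}.

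Thus, for at least a $\gamma/2$ fraction of the hyperplanes $H$, the set where $\sigma\ne\omega$ has density at most $\tau$ in $\Gr(H,m)$. By Fact~\ref{fact:sample}, this density has variance at most $2^{1-t}=2\gamma^3$ over a uniform $H$. So its mean, which is the distance between $\sigma$ and $\omega$, is at most $\tau+2\gamma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pencil}]
Fix an absolute constant $s\ge18$ with $6\sum_{t>s}2^{-t/3}\le1/50$, and assume that $m,n-m\ge s$. An \emph{interval} $I$ is the set of $m$-dimensional subspaces lying between given subspaces $K\subset N$ of dimensions $m-s$ and $m+s$. We identify it with $\Gr(N/K,s)$. Let $\pi$ be the probability, over a uniform interval $I$, that $\sigma|_I$ is not a codeword. By a union bound, $\pi\le N_s\rej(\sigma)$, where the constant $N_s$ is the number of pencils in an interval. It suffices to show that the distance $\alpha$ of $\sigma$ from the code is at most $2\pi$. We may assume that $\pi\le1/2$.

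Apply Claim~\ref{claim:glue} repeatedly, until the ambient dimension is $m+s$. The map $L\mapsto L^\perp$ preserves pencils, and hence maps codewords to codewords. In the dual space, restricting to a hyperplane amounts to restricting to the subspaces that contain a given non-zero vector. We apply Claim~\ref{claim:glue} repeatedly in the dual as well, until we reach an interval. This gives
\[
\D(\sigma)\le\E_I\D(\sigma|_I)+\frac1{50}\le\frac\pi{20}+\frac1{50}<\frac1{20}.
\]
Hence $\alpha<1/20$.

Let $\mu_I$ be the density in $I$ of the set where $\sigma$ differs from a fixed nearest codeword. Then $\E\mu_I=\alpha$. Applying Fact~\ref{fact:sample} to the choice of $N$, and then to the choice of $K$, gives $\Var\mu_I\le2^{1-s}\alpha$. So $\E\mu_I^2\le\alpha/10$, and
\[
\Pr[0<\mu_I\le1/4]\ge\E\mu_I-4\E\mu_I^2\ge\alpha/2 .
\]
If $0<\mu_I\le1/4$, then $\sigma|_I$ is not a codeword, by Claim~\ref{claim:forms}. Therefore $\pi\ge\alpha/2$, and we may take $C_1=\max(s,2N_s)$.
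\end{proof}

\end{document}
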